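\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage,graphicx}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\TVD}{\mathsf{TVD}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\BC}{\mathsf{BC}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

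\title{Lifting Multi-Pass Streaming Algorithms:\\ Adaptive Sketches and Optimal Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gribelyuk, Lin, Woodruff, Yu, and Zhou (STOC 2025) lifted lower bounds for real linear sketches to integer linear sketches. Jiang, Liu, and Yu (2026) carried these bounds to all one-pass turnstile algorithms on streams of polynomial length. We prove a lifting theorem for any number of passes. An algorithm with $p$ passes and $S$ bits of memory can be simulated by $(2p-1)S/L$ adaptive real linear measurements, up to a rounding of each input coordinate by $2^L\poly(n,p,L)$. Alternatively, $p$ rounds of adaptivity and $\binom{p+1}{2}S/L$ measurements suffice. For $L=O(\log n)$ and polynomially bounded inputs, only streams of polynomial length are used. The first bound has the optimal leading constant for $p=1$ and is optimal within a factor of two for every $p$.

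As consequences, finding an $\ell_2$ heavy hitter in a constant number $p$ of passes takes $\Theta(\log^{1+1/p}n)$ bits, and spectral rank-one approximation of a $d\times d$ matrix takes $2^{-O(p)}d^2\log d$ bits. For integer sketches with $r$ rows we also sharpen the original lifting theorem. Its $4r$ rows become $(1+\alpha)r$ for any constant $\alpha>0$, and its polynomial variance can be made polylogarithmic at the price of a logarithmic factor in the number of rows.
\end{abstract}

\section{Introduction}
In the turnstile streaming model, a vector $x\in\Z^n$ is presented as a sequence of insertions and deletions. An algorithm with little memory reads the sequence one or more times and then answers a question about $x$. The usual algorithms store linear measurements of $x$, and use the answers from one pass to choose the measurements for the next.

Lower bounds for linear measurements are easiest to prove over the reals, where the input can be a signal plus Gaussian noise. Such bounds do not immediately say anything about integer inputs, since one real measurement can encode an entire integer vector. The lifting theorem of Gribelyuk, Lin, Woodruff, Yu, and Zhou~\cite[Theorem~1.1]{GLWYZ25} addresses this difficulty for problems that tolerate small perturbations. It turns a sketch with $r$ rows of polynomially bounded integers, correct on discrete Gaussian inputs of large polynomial variance, into a real sketch with $4r$ rows that is correct on continuous Gaussian inputs.

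Jiang, Liu, and Yu~\cite{JLY26} then removed the assumption of linearity. For smooth problems at a scale $R\ge\poly(n)$, they convert a one-pass $S$-bit algorithm for streams of length $\poly(R)$ into an integer sketch with $O(S/\log R)$ rows. Composing the two results gives the strongest lifting theorem known to us. It has been used, for example, for Schatten norms~\cite{Yang26}.

Both results concern a single pass. There are also strong lower bounds for \emph{adaptive} real measurements, for sparse recovery~\cite{PW13,ACD13} and for matrix recovery~\cite{KW23}. The multi-pass reduction of Ai, Hu, Li, and Woodruff~\cite{AHLW16}, which extends~\cite{LNW14}, produces modular sketches and needs streams of at least doubly exponential length. This leaves the following question.
\begin{quote}
\emph{Do lower bounds for adaptive real measurements imply memory lower bounds for multi-pass algorithms on streams of polynomial length?}
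\end{quote}

\subsection{Our Contributions: Lifting Framework and Applications}
We show that they do, with one round of adaptivity for each pass.

\begin{theorem}[Informal, see Theorem~\ref{thm:main}]\label{thm:informal}
Let $L\ge1$ and $\sigma=2^L\poly(n,p,L,1/\delta)$. Suppose that a $p$-pass algorithm with $S$ bits of memory solves a problem with error $\delta_0$ on turnstile streams of length at most $D\sigma^2$. Then there is an adaptive real sketch that, for every $y\in\R^n$ with $\|y\|_2\le D$, outputs with probability at least $1-\delta_0-\delta$ a valid answer for some $x\in\Z^n$ with $\|x-y\|_\infty\le\sigma$. The sketch can be chosen to use either
\begin{enumerate}
\item $p$ rounds and at most $\binom{p+1}{2}S/L$ measurements in total, or
\item $2p-1$ rounds and at most $(2p-1)S/L$ measurements in total.
\end{enumerate}
\end{theorem}

The theorem applies to arbitrary search problems and assumes no input distribution. For $p=1$ it gives a non-adaptive sketch with $S/L$ rows. This is $(1+o(1))S/\log\sigma$ when $\log\sigma\gg\log(n/\delta)$, and the constant $1$ cannot be improved. For general $p$, the factor $2p-1$ cannot be reduced below $p$ (Proposition~\ref{prop:tight}). We obtain the following multi-pass bounds.

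\begin{theorem}\label{thm:apps}
Consider $p$-pass algorithms with error $1/3$ on turnstile streams whose length is a sufficiently large fixed polynomial in the dimension.
\begin{enumerate}
\item (Heavy hitters) For every constant $p$, finding the coordinate $i$ under the promise $|x_i|>10^4\|x_{-i}\|_2$ requires $\Omega(\log^{1+1/p}n)$ bits. This many bits suffice if random bits are not charged. (See Lemmas~\ref{lem:hh} and~\ref{lem:hhub}.)
\item (Low-rank approximation) Given a $d\times d$ matrix $M$, finding a matrix $M'$ of rank at most one with $\|M-M'\|_{op}\le2\sigma_2(M)$ requires $2^{-O(p)}d^2\log d$ bits. (See Lemma~\ref{lem:lra}.)
\item ($L_q$ estimation) For every constant $q>2$, approximating $\|x\|_q$ within a factor of two requires $\Omega(n^{1-2/q}(\log n)/p)$ bits. (See Lemma~\ref{lem:lq}.)
\end{enumerate}
\end{theorem}

The first item extends the one-pass bound $\Omega(\log^2n)$ for heavy hitters~\cite{JST11}. Its exponent depends on lifting $p$ passes to exactly $p$ rounds. By the second item, storing the whole matrix is optimal for any constant number of passes. Moreover, memory $d^{2-\Omega(1)}$ forces $\Omega(\log d)$ passes, which is the number used by the power method. Table~\ref{tab:apps} compares these bounds with earlier ones.

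\begin{table}[ht]
\centering
\resizebox{\textwidth}{!}{
\begin{tabular}{c|c|c|c}
& Adaptive real sketches & Previous multi-pass LB (bits) & Our LB (bits)\\\hline
Heavy hitter, $p=O(1)$ & $\Omega(\log^{1/p}n)$ rows~\cite{PW13} & $\Omega(\log n)$ (output size) & $\Omega(\log^{1+1/p}n)$\\
Rank-one approximation & $d^2/(\log d)^{O(p)}$ rows~\cite{KW23} & $\Omega(d)$ (output size) & $2^{-O(p)}d^2\log d$\\
$L_q$ estimation, $q>2$ & $\Omega(n^{1-2/q})$ rows, cf.~\cite{ACD13} & $\Omega(n^{1-2/q}/p)$~\cite{Gro09} & $\Omega(n^{1-2/q}(\log n)/p)$
\end{tabular}}
\caption{Consequences of Theorem~\ref{thm:informal}, with the earlier bounds known to us for $p\ge2$.}
\label{tab:apps}
\end{table}

Our theorem is a tool for lower bounds, and the sketch need not be efficiently computable. For one pass,~\cite{JLY26} also treats exact problems, strict turnstile streams, and non-uniform branching programs. We do not address those settings, or the adversarial attack of~\cite{GLWYZ25}.

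\subsection{Our Contributions: Integer Sketches}
In the original setting of~\cite{GLWYZ25}, a separate short argument gives better parameters.

\begin{theorem}[Informal, see Theorem~\ref{thm:integer}]
Let $A\in\Z^{r\times n}$ have entries bounded by $M$, let $\theta\ge2$, and let $s=O(\theta\log(n/\delta))$ be large enough. There is a real sketch with at most
\[r\left(1+\frac{\log(M\sqrt n)}{\log\theta}\right)\]
rows with the following property. For every $z\in\Z^n$ and $\Sigma\succeq s^2I_n$, on input $y\sim\calN(z,\Sigma-s^2I_n)$ it recovers $Ax$ with probability $1-\delta$, where $x$ is a discrete Gaussian with parameters $(z,\Sigma)$ that lies close to $y$. If $\Sigma\succeq(\sqrt n s^2/\delta)I_n$, the same holds for $y\sim\calN(z,\Sigma)$.
\end{theorem}

Taking $\theta=(M\sqrt n)^{1/\alpha}$ gives $(1+\alpha)r$ rows at polynomial variance, in place of $4r$. Taking $\theta=2$ gives $O(r\log(Mn))$ rows at standard deviation $O(\log(n/\delta))$. Unlike the formal theorem in~\cite{GLWYZ25}, ours needs no upper bound on $\Sigma$ or on its condition number.

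\subsection{Technical Overview}
\paragraph{Hiding the input.}
As in~\cite{JLY26}, and earlier in~\cite{HLY19} for modular updates, we write the input $y$ as a sum of many large random blocks and record the memory states between blocks. These states form the transcript of a protocol with one player per block. We also take from these works the plan of measuring the heavy Fourier frequencies of the conditioned blocks and proving shift invariance in the remaining directions.

\paragraph{The difficulty with a second pass.}
In one pass, one can arrange that only the last block depends on $y$, so all earlier states can be sampled without knowing $y$. In later passes every state may depend on $y$. Given the states, the blocks are also dependent, because they sum to $y$. The probability of a transcript is essentially the value of a convolution at the single point $y$. Shift invariance in total variation does not control such a value.

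\paragraph{Silent segments.}
We cut the computation into epochs, during each of which some group of players is silent. In that group we choose a random short segment of players. The dependence caused by fixing the sum has bounded relative entropy, so little of it falls on this segment. This lets us turn shift invariance of the segment's sum into a \emph{pointwise lower bound}: a typical transcript for $y$ is almost as likely under every $y'$ that agrees with $y$ on the segment's heavy frequencies. The sketch weights each continuation of the transcript by its smallest likelihood over all such $y'$, so a one-sided bound is enough. The step-by-step simulation is in the spirit of query-to-communication lifting~\cite{GPW17}.

\paragraph{Square roots and entropy.}
To prove shift invariance, we take the Fourier transform of the \emph{square root} of the density of the segment's sum. Its mass outside the heavy frequencies is controlled by the entropy increments of the partial sums, and these telescope. Deducing almost invariance from small entropy increments is an idea of Kaimanovich and Vershik~\cite{KV83}.

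\paragraph{Counting the measurements.}
Each new heavy frequency confines a typical block of the segment to a set of measure about $2^{-L}$. Each block accounts for only $S$ bits per pass, so there are at most $S/L$ such frequencies per pass. This is a version of Chang's lemma~\cite{Cha02}. We apply it to the actual blocks, which lets us count the frequencies from different passes together.

\paragraph{Integer sketches.}
Following~\cite{GLWYZ25}, we add rows until the kernel lattice is smooth. We choose the new kernel by minimizing a normalized determinant, as in the canonical filtration of a lattice~\cite{Gra84}. The reverse Minkowski theorem~\cite{RS24} then gives smoothness.

\section{Preliminaries}
We write $\log$ for the binary logarithm and measure information in nats. The vector $x_{-i}$ is $x$ without coordinate $i$, and $\sigma_2(M)$ is the second singular value of $M$.

A \emph{turnstile stream} is a sequence of updates $\pm e_i$ whose sum is the input $x\in\Z^n$. A \emph{$p$-pass $S$-bit algorithm} reads the stream $p$ times and has a state in $\{0,1\}^S$. Its transitions may depend arbitrarily on the state, the update, the pass number, a read-only random string, and fresh coins. Its output depends on the final state and the randomness. The number of random bits is finite and is not charged.

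A \emph{problem} $\calP$ assigns a set $\calP(x)$ of valid outputs to each $x\in\Z^n$. In a promise problem, all outputs are valid outside the promise. For $y\in\R^n$, let
\[\calP_\sigma(y)=\bigcup\{\calP(x):x\in\Z^n,\ \|x-y\|_\infty\le\sigma\}.\]

\begin{definition}[Adaptive real sketch]
An adaptive real sketch is a randomized procedure with input $y\in\R^n$. In each round it chooses a list of vectors $\xi\in\R^n$, depending on earlier answers, and learns the numbers $\ip{\xi}{y}$. Its dimension is the maximum total number of vectors over all rounds.
\end{definition}

\subsection{Gaussians and Information}
Let $\gamma$ be the standard Gaussian measure on $\R^n$ and $\varphi$ its density. Let $\varphi_\Sigma$ be the density of $\calN(0,\Sigma)$, and put $\varphi_v=\varphi_{vI_n}$ for a scalar $v$. The discrete Gaussian $\calD(c,\Sigma)$ gives $x\in\Z^n$ mass proportional to $\varphi_\Sigma(x-c)$. For a probability measure $\mu$, put $\widehat\mu(\xi)=\E_{Z\sim\mu}e^{\mathrm{i}\ip{\xi}{Z}}$. For densities $f,f'$, put $\BC(f,f')=\int\sqrt{ff'}$. We use the following standard facts.

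\begin{fact}\label{fact:info}
\begin{enumerate}
\item $\TVD\le\sqrt{\KL/2}$, $\TVD\le\sqrt{2(1-\BC)}$, and $\|\sqrt f-\sqrt{f'}\|_2^2\le\KL(f\|f')$. Convolving both densities with the same probability measure does not decrease $\BC$.
\item If $Q$ is a product measure, then $\KL(P\|Q)$ is at least the sum of the divergences between corresponding marginals.
\item (Donsker--Varadhan) $\E_PF\le\KL(P\|Q)+\ln\E_Qe^F$.
\item A random vector in $\R^n$ whose covariance has trace at most $v$ has differential entropy at most $\frac n2\ln(2\pi ev/n)$. Hence, in dimension at most $k$ and for an independent standard Gaussian $G$, we have $I(Z;Z+G)\le\frac k2\ln(1+\E\|Z\|_2^2/k)\le\frac12\E\|Z\|_2^2$.
\item (Fano) Suppose each fixed output is correct for $Z$ with probability at most $\beta$. If an output computed from $Y$ is correct with probability at least $0.6$, then $I(Z;Y)\ge0.6\ln(1/\beta)-\ln2$.
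\end{enumerate}
\end{fact}

\subsection{Lattice Theory}
The determinant and the dual $\calL^*$ of a lattice $\calL$ are taken in its span, and $\det\{0\}=1$. A sublattice of $\calL$ is \emph{primitive} if it is the intersection of $\calL$ with a subspace. We use three standard facts. The squared determinant of a sublattice of $\Z^n$ is a positive integer. If $\Gamma\subseteq\calL^*$ is primitive, then
\begin{equation}\label{eq:dual}
\det(\calL\cap\Gamma^\perp)=\det\calL\cdot\det\Gamma.
\end{equation}
Finally, call $\calL$ \emph{$(s,\eta)$-smooth} if $\sum_{w\in\calL^*\setminus\{0\}}e^{-2\pi^2s^2\|w\|_2^2}\le\eta$, following~\cite{MR07}. In that case Poisson summation gives, for every $c\in\R^n$,
\begin{equation}\label{eq:poisson}
\sum_{v\in\calL}\varphi_{s^2}(v+c)\in[1-\eta,1+\eta]\cdot\frac{\varphi^\perp_{s^2}(\Pi c)}{\det\calL}.
\end{equation}
Here $\Pi$ projects onto the orthogonal complement of the span of $\calL$, and $\varphi^\perp_{s^2}$ is the Gaussian density of variance $s^2$ on that complement.

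\begin{theorem}[Reverse Minkowski theorem~\cite{RS24}]\label{thm:rm}
Let $\calL$ have rank at most $n$, and suppose all its sublattices have determinant at least $1$. Then $\sum_{w\in\calL}e^{-\pi t_0^2\|w\|_2^2}\le3/2$ for $t_0=10(\log n+2)$.
\end{theorem}

\section{Lifting Framework}
Fix positive integers $n,p,S,L$ with $S\le nL$, a number $\delta\in(0,1/2]$, and $g\in\{2,p+1\}$. The two values of $g$ will give the two parts of the theorem. Put $\kappa=npL/\delta$ and
\[\eps=\frac{\delta}{20p},\quad H=C_0\kappa^2,\quad B=\frac H{\eps^3},\quad t=\Big\lceil\frac H{\eps^2}\Big\rceil,\quad m=\lceil81\cdot4^LB\rceil,\quad N=gtm+1.\]
We have $N=O(C_0^24^L\kappa^{10})$. So for a sufficiently large absolute constant $C_0$,
\begin{equation}\label{eq:H}
H\ge2pS+3+n\ln N.
\end{equation}

\subsection{Heavy Frequencies}
\begin{definition}
A \emph{box} is a product $R=R_1\times\dots\times R_m$ of subsets of $\R^n$ of positive measure. It is \emph{large} if $\gamma^m(R)\ge e^{-m(pS+1)}$. Put $\mu_i=\gamma(\cdot\mid R_i)$. A vector $\xi\in\R^n$ is a \emph{heavy frequency} of $R$ if
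\[\Delta_R(\xi):=\sum_{i=1}^m\big(1-|\widehat{\mu_i}(\xi)|\big)\le H/\eps^2.\]
\end{definition}

We first show that the sum of the conditioned blocks barely changes under shifts orthogonal to the heavy frequencies.

\begin{lemma}[Shift lemma]\label{lem:shift}
Let $R$ be a large box, and let $f$ be the density of $\mu_1*\dots*\mu_m$. Suppose every heavy frequency of $R$ is within distance $1$ of a subspace $V$. Then $\TVD(f,f(\cdot+v))\le3\eps$ for all $v\perp V$ with $\|v\|_2\le2\eps$.
\end{lemma}
\begin{proof}
Put $a=pS+1$ and $a_i=-\ln\gamma(R_i)$. The average of the $a_i$ is at most $a$, so after reordering we have $a_1\le a$. Let $Z_i\sim\mu_i$ be independent, let $U_i=Z_1+\dots+Z_i$, and let $\mathrm h$ denote differential entropy. The density of $U_1$ is at most $e^a(2\pi)^{-n/2}$, so $\mathrm h(U_1)\ge\frac n2\ln(2\pi)-a$. By Jensen's inequality,
\[\E\|Z_i\|_2^2\le4\ln\E e^{\|Z_i\|_2^2/4}\le4\ln(e^{a_i}2^{n/2})\le4a_i+2n.\]
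Fact~\ref{fact:info}(4) then gives
\[\mathrm h(U_m)\le\tfrac n2\ln\big(2\pi e\,m(2+4a/n)\big)\le\tfrac n2\ln(2\pi)+\tfrac n2\ln(2em)+a.\]
Each $U_i$ has a bounded density and finite variance, hence finite entropy, and $I(Z_i;U_i)=\mathrm h(U_i)-\mathrm h(U_{i-1})$ for $i\ge2$. Using $2em\le N^2$ and \eqref{eq:H},
\begin{equation}\label{eq:telescope}
\sum_{i=2}^mI(Z_i;U_i)\le2a+\tfrac n2\ln(2em)\le H-1.
\end{equation}

The function $\sqrt f$ is a unit vector in $L^2(\R^n)$. Let $\nu$ be the probability measure whose density is proportional to the squared modulus of its Fourier transform. By Plancherel's theorem,
\[\beta(w):=\BC(f,f(\cdot+w))=\int\cos\ip{\xi}{w}\,d\nu(\xi).\]
Fix $i\ge2$. Let $f_z$ be the density of $U_{i-1}+z$, let $\bar f$ be the density of $U_i$, and let $Z_i'$ be an independent copy of $Z_i$. Since $U_m$ is $U_{i-1}$ plus an independent vector, $\beta(z-z')\ge\BC(f_z,f_{z'})$. Therefore
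\begin{align*}
\int(1-|\widehat{\mu_i}|^2)\,d\nu=1-\E\beta(Z_i-Z_i')
&\le1-\big\|\E\sqrt{f_{Z_i}}\big\|_2^2\\
&\le\E\big\|\sqrt{f_{Z_i}}-\sqrt{\bar f}\big\|_2^2
\le\E\,\KL(f_{Z_i}\|\bar f)=I(Z_i;U_i).
\end{align*}
The second inequality holds because the variance of the random unit vector $\sqrt{f_{Z_i}}$ is at most its mean squared distance from any fixed vector.

Sum over $i$, bounding the term $i=1$ by $1$. By \eqref{eq:telescope}, $\int\Delta_R\,d\nu\le H$. So the frequencies that are not heavy have $\nu$-measure at most $\eps^2$. A heavy frequency satisfies $|\ip{\xi}{v}|\le\|v\|_2\le2\eps$. It follows that $1-\beta(v)\le2\eps^2+(2\eps)^2/2=4\eps^2$, and the total variation distance is at most $\sqrt8\,\eps$.
\end{proof}

Call a list $\xi_1,\dots,\xi_k$ \emph{separated} if each vector is at distance more than $1$ from the span of the preceding ones.

\begin{lemma}[Small-ball lemma]\label{lem:ball}
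For every separated list $\xi_1,\dots,\xi_k$ and all real numbers $\theta_{il}$,
\[\gamma^m\Big\{(z_1,\dots,z_m):\sum_{l=1}^k\sum_{i=1}^m\big(1-\cos(\ip{\xi_l}{z_i}-\theta_{il})\big)\le kB\Big\}\le2^{-Lkm}.\]
\end{lemma}
\begin{proof}
Let $W$ be a real Gaussian with any mean and variance at least $1$. Its density is unimodal, so the density of $W$ modulo $2\pi$ is at most $\frac1{\sqrt{2\pi}}+\frac1{2\pi}<0.6$. We have $1-\cos u\ge2u^2/\pi^2$ on $[-\pi,\pi]$. Thus, for $\lambda>0$,
\[\E e^{-\lambda(1-\cos W)}\le0.6\sqrt{\pi^3/(2\lambda)}\le3/\sqrt\lambda.\]
By separation, $\ip{\xi_l}{z_i}$ conditioned on $\ip{\xi_1}{z_i},\dots,\ip{\xi_{l-1}}{z_i}$ is Gaussian with variance at least $1$. Markov's inequality therefore bounds the measure by $e^{\lambda kB}(3/\sqrt\lambda)^{km}$. For $\lambda=m/B$ this equals $(3e\sqrt{B/m})^{km}\le2^{-Lkm}$.
\end{proof}

\subsection{Protocols with Gaussian Inputs}
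In this subsection and the next, fix a deterministic protocol of the following form. Players $1,\dots,N$ hold $X_1,\dots,X_N\in\R^n$ and speak in this order, $p$ times over. Each message has $S$ bits. It is a measurable function of the speaker's index and input, the pass number, and the preceding message. A \emph{transcript} $\tau$ is an initial part of the sequence of messages. The inputs that produce $\tau$ form a product set $\prod_iR_i(\tau)$.

Let $P_y$ be the law of $N$ independent standard Gaussian vectors conditioned to have sum $y$. Explicitly, $X_N=y-\sum_{i<N}X_i$, and $X_{<N}$ has density $\varphi(y-\sum_{i<N}X_i)/\varphi_N(y)$ with respect to $\gamma^{N-1}$. For $\|y\|_2\le\eps$, this density is at most
\begin{equation}\label{eq:density}
eN^{n/2}\le2^{-pS}e^H.
\end{equation}
Let $\ell_\tau(y)$ be the probability of $\tau$ under $P_y$. For every $y$,
\begin{equation}\label{eq:conv}
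\varphi_N(y)\,\ell_\tau(y)=\big(\varphi1_{R_1(\tau)}*\dots*\varphi1_{R_N(\tau)}\big)(y).
\end{equation}
In particular, $\ell_\tau$ is continuous.

Divide the first $N-1$ players into $g$ consecutive \emph{groups}, and each group into $t$ consecutive \emph{segments} of $m$ players. A \emph{turn} consists of the messages of one group in one pass. We attach the message of player $N$ to the turn of group $g$, although this player belongs to no segment. For a segment $T$, put $X_T=(X_i)_{i\in T}$ and $R_T(\tau)=\prod_{i\in T}R_i(\tau)$. The \emph{view} of $T$ consists of the messages that its players have received and sent in their turns so far. After $j$ turns of its group, the view has at most $2^{(m+1)jS}$ possible values. It determines $R_T$ at that time and at all earlier times.

\begin{lemma}[Decoupling lemma]\label{lem:decouple}
Fix $y$ with $\|y\|_2\le\eps$, a group, and a number of turns. Let $\tau$ be the transcript of that many turns under $P_y$, and let $T$ be an independent uniform segment of the group. Let $d(\tau,T)$ be the total variation distance between the law of $X_T$ given $\tau$ and $\gamma^m(\cdot\mid R_T(\tau))$. Then
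\[\E\,d(\tau,T)\le\eps\qquad\text{and}\qquad\Pr[R_T(\tau)\text{ is not large}]\le\eps.\]
\end{lemma}
\begin{proof}
Let $P$ be the joint law of $(X_{<N},\tau)$. Let $Q$ be their joint law when $X_{<N}\sim\gamma^{N-1}$ and player $N$ sends independent uniform messages. Player $N$ sends at most $pS$ bits, so \eqref{eq:density} gives $dP/dQ\le e^H$. By the chain rule,
\[\E_{\tau\sim P}\,\KL\big(P(\cdot\mid\tau)\,\|\,Q(\cdot\mid\tau)\big)\le H.\]
The measure $Q(\cdot\mid\tau)$ is the product of the measures $\gamma(\cdot\mid R_i(\tau))$ for $i<N$. By Fact~\ref{fact:info}(2), the expected divergence on a random one of the $t$ segments is at most $H/t\le\eps^2$. Pinsker's and Jensen's inequalities give the first claim.

For the second claim, fix $T$. There are at most $2^{(m+1)pS}\le e^{mpS}$ views. A view can occur only if $X_T$ lies in its product set. If that set is not a large box, \eqref{eq:density} bounds this probability by $e^He^{-m(pS+1)}$. The total is at most $e^{H-m}\le\eps$.
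\end{proof}

\subsection{The Simulation}
Cut the $pg$ turns into $J=pg/(g-1)\le2p$ \emph{epochs} of $g-1$ consecutive turns. In each epoch exactly one group has no turn, and we call it \emph{silent}. Let $p_a$ be the number of turns of group $a$ before the last epoch in which it is silent.
\begin{itemize}
\item If $g=p+1$, then $J=p+1$. Group $p+2-j$ is silent in epoch $j$, after $j-1$ of its turns. So $\sum_ap_a=\binom{p+1}2$.
\item If $g=2$, then $J=2p$, $p_1=p$, and $p_2=p-1$. So $\sum_ap_a=2p-1$.
\end{itemize}
The sketch is given in Figure~\ref{fig:sketch}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Input:} linear measurements of a vector $y$ with $\|y\|_2\le\eps$.

Choose an independent uniform segment $T_a$ in each group $a$. Start with an empty transcript $\tau$ and empty lists $\Xi_1,\dots,\Xi_g$. For each epoch, with silent group $a$:
\begin{enumerate}
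\item While $R_{T_a}(\tau)$ has a heavy frequency at distance more than $1$ from the span of $\Xi_a$, append one such frequency to $\Xi_a$. Choose it by a fixed rule that depends only on the box and the list.
\item In one round, measure $\ip{\xi}{y}$ for all newly appended $\xi$. This determines the set
\[Y=\{y':\|y'\|_2\le\eps,\ \ip{\xi}{y'}=\ip{\xi}{y}\text{ for all }\xi\in\Xi_a\}.\]
\item Give each extension $\tau'$ of $\tau$ by one epoch the weight $w(\tau')=\min_{y'\in Y}\ell_{\tau'}(y')$. Replace $\tau$ by an extension drawn with probability proportional to its weight. If all weights are zero, fail.
\end{enumerate}
\end{minipage}}
\caption{An adaptive real sketch that samples a transcript.}
\label{fig:sketch}
\end{figure}

Each list is separated, so Step~1 terminates. By \eqref{eq:conv}, the sets $R_i(\tau)$ always have positive measure. In the first epoch the box is the whole space, so $\Delta_R(\xi)=m(1-e^{-\|\xi\|_2^2/2})>H/\eps^2$ whenever $\|\xi\|_2>1$. Nothing is measured in that epoch, and the sketch uses at most $J-1$ rounds.

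The lists are functions of the segments and the transcript. They are therefore also defined in the \emph{true experiment}, where we run the protocol under $P_y$ and choose the segments independently.

\begin{lemma}[Simulation lemma]\label{lem:sim}
For $\|y\|_2\le\eps$, the joint law of the segments and the final transcript in Figure~\ref{fig:sketch} is within total variation distance $12p\eps$ of their law in the true experiment.
\end{lemma}
\begin{proof}
Fix the segments and a complete transcript of positive probability under $P_y$. Let $\tau_j$ be its first $j$ epochs. Define $e_j\in[0,1]$ by $w(\tau_j)=(1-e_j)\ell_{\tau_j}(y)$, where $w$ is computed from $\tau_{j-1}$ as in the figure. Since $y\in Y$, the weights of the extensions of $\tau_{j-1}$ sum to at most $\ell_{\tau_{j-1}}(y)$. So the sketch produces $\tau_J$ with probability at least
\[\prod_{j=1}^J\frac{(1-e_j)\ell_{\tau_j}(y)}{\ell_{\tau_{j-1}}(y)}\ge\ell_{\tau_J}(y)\Big(1-\sum_je_j\Big).\]
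The distance is thus at most $\sum_j\E e_j$, with expectations in the true experiment. It suffices to show $\E e_j\le6\eps$.

Let $a$ be silent in epoch $j$, and let $T=T_a$. Then $R_T(\tau_j)=R_T(\tau_{j-1})$. Call this box $R$ and suppose it is large. Let $f$ be its density from Lemma~\ref{lem:shift}. By \eqref{eq:conv}, the function $F=\varphi_N\ell_{\tau_j}$ equals $f*\tilde f$, where $\tilde f\ge0$ is $\gamma^m(R)$ times the convolution of the factors outside $T$. Under $P_y$ and given $\tau_j$, the sum $U=\sum_{i\in T}X_i$ has density $f(u)\tilde f(y-u)/F(y)$.

Take any $y+v\in Y$. Then $v\perp\Xi_a$ and $\|v\|_2\le2\eps$, so Lemma~\ref{lem:shift} applies by Step~1. Put $\chi(u)=\min\{1,f(u+v)/f(u)\}$, with $\chi(u)=0$ where $f(u)=0$. As $\chi$ takes values in $[0,1]$,
\begin{align*}
\frac{F(y+v)}{F(y)}=\int\frac{f(u+v)\tilde f(y-u)}{F(y)}\,du
&\ge\E[\chi(U)\mid\tau_j]\\
&\ge\int\chi f-d(\tau_j,T)\ge1-3\eps-d(\tau_j,T).
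\end{align*}
The last step uses $\int\chi f=1-\TVD(f,f(\cdot+v))$. Also, $\varphi_N(y)/\varphi_N(y+v)\ge e^{-\eps^2/(2N)}\ge1-\eps$. These bounds hold for all of $Y$, so $e_j\le4\eps+d(\tau_j,T)$ whenever $R$ is large. Lemma~\ref{lem:decouple} now gives $\E e_j\le6\eps$.
\end{proof}

\begin{lemma}[Dimension lemma]\label{lem:dim}
Let $\|y\|_2\le\eps$. In the true experiment, with probability at least $1-6p\eps$, the final lists satisfy $|\Xi_a|\le p_aS/L$ for every $a$.
\end{lemma}
\begin{proof}
Suppose $\xi$ is appended to $\Xi_a$ when the box of $T=T_a$ is $R$. Using the measures $\mu_i$ of this box, and the convention $\arg0=0$, define
\[F_\xi(z)=\sum_{i\in T}\big(1-\cos(\ip{\xi}{z_i}-\arg\widehat{\mu_i}(\xi))\big).\]
This function is nonnegative, and its mean under $\gamma^m(\cdot\mid R)$ is $\Delta_R(\xi)\le\eps B$.

The vectors appended in epoch $j$ are determined by $T$ and $\tau_{j-1}$. Let $k_j$ be their number. By Markov's inequality, the sum of their values $F_\xi(X_T)$ exceeds $k_jB$ with conditional probability at most $\eps+d(\tau_{j-1},T)$. Apply Lemma~\ref{lem:decouple} and sum over the epochs. Except with probability $2J\eps\le4p\eps$, every group satisfies
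\begin{equation}\label{eq:confined}
\sum_{\xi\in\Xi_a}F_\xi(X_{T_a})\le|\Xi_a|\,B.
\end{equation}

Now fix $a$ and $T_a$. The final list $\Xi_a$ and its functions $F_\xi$ are determined by the view of $T_a$ after $p_a$ turns. Fix a value of this view whose list has length $k>p_aS/L$. By integrality, $kL\ge p_aS+1$. By Lemma~\ref{lem:ball} and \eqref{eq:density}, the unconditional probability that $X_{T_a}$ satisfies \eqref{eq:confined} for these fixed functions is at most $e^H2^{-m(p_aS+1)}$. A union bound over the views shows that \eqref{eq:confined} and $|\Xi_a|>p_aS/L$ hold together with probability at most
\[2^{(m+1)p_aS}\cdot e^H2^{-m(p_aS+1)}\le e^{2H}2^{-m}\le\eps.\]
There are $g\le2p$ groups, which completes the proof.
\end{proof}

\subsection{Putting It All Together}
\begin{theorem}[Multi-pass lifting]\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $n,p,S,L$ be positive integers, let $D\ge1$ and $\delta\in(0,1/2]$, and put $\sigma=2^L(npL/\delta)^C$. Suppose a $p$-pass $S$-bit algorithm solves $\calP$ with error at most $\delta_0$ on every turnstile stream of length at most $D\sigma^2$. Then there are adaptive real sketches with
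\begin{enumerate}
\item $p$ rounds and dimension at most $\binom{p+1}2S/L$, and
\item $2p-1$ rounds and dimension at most $(2p-1)S/L$,
\end{enumerate}
each of which outputs an element of $\calP_\sigma(y)$ with probability at least $1-\delta_0-\delta$, for every $y\in\R^n$ with $\|y\|_2\le D$.
\end{theorem}
\begin{proof}
If $S>nL$, measure all coordinates of $y$ and run the algorithm on a shortest stream for $\lfloor y\rfloor$. So assume $S\le nL$, and use the parameters of this section.

Put $\rho=D/\eps$ and $b=1+\sqrt{2\ln(2nN/\eps)}$. Draw $(X_1,\dots,X_N)\sim P_{y/\rho}$ and independent uniform vectors $u_i\in\{0,\frac1N,\dots,\frac{N-1}N\}^n$. Player $i$ forms $x_i=\lfloor\rho X_i+u_i\rfloor$ if $\|X_i\|_\infty\le b$, and $x_i=0$ otherwise. It writes $x_i$ as $\|x_i\|_1$ updates in a fixed order. The concatenated stream has length at most $Nn(\rho b+1)$, which is at most $D\sigma^2$ for large $C$. So the algorithm outputs an element of $\calP(x)$, where $x=\sum_ix_i$, with probability at least $1-\delta_0$.

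Each coordinate of each $X_i$ is Gaussian with mean in $[-1,1]$ and variance at most $1$. Thus $\|X_i\|_\infty\le b$ for all $i$, except with probability $\eps$. Given the $X_i$, the vectors $\lfloor\rho X_i+u_i\rfloor$ are independent. Each of their coordinates lies in an interval of length $1$ and has mean within $1/N$ of the corresponding coordinate of $\rho X_i$. By Hoeffding's inequality, except with a further probability $\eps$,
\[\|x-y\|_\infty\le1+\sqrt{N\ln(2n/\eps)}\le\sigma.\]
Hence the output lies in $\calP_\sigma(y)$ with probability at least $1-\delta_0-2\eps$.

The sketch first samples the $u_i$ and all the randomness of the algorithm, using separate fresh coins for each player and pass. Passing the memory state from player to player is then a deterministic protocol of the form considered above, and its transcript determines the output. The sketch runs Figure~\ref{fig:sketch} on $y/\rho$ and reports this output. It stops without measuring if some list $\Xi_a$ becomes longer than $p_aS/L$. By Lemmas~\ref{lem:sim} and~\ref{lem:dim}, its error is at most $\delta_0+2\eps+18p\eps\le\delta_0+\delta$. It uses at most $J-1$ rounds and $\sum_ap_aS/L$ measurements. The choices $g=p+1$ and $g=2$ give the two claims.
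\end{proof}

In lower bounds against sketches, we may fix the randomness of the sketch and make all its measurement vectors orthonormal by Gram--Schmidt. If the input is $z+G$ with $G\sim\gamma$, and round $j$ uses the matrix $Q_j$, then the answer in that round has law $\calN(Q_jz,I)$ given $z$ and the earlier answers.

\begin{proposition}[Tightness]\label{prop:tight}
Fix $p$, $\delta=1/4$, and $\delta_0=0$. Let $n\to\infty$ and $L/\log n\to\infty$. There are a problem, a radius $D$, and a $p$-pass $S$-bit algorithm such that every sketch with the guarantee of Theorem~\ref{thm:main} has dimension at least $(1-o(1))pS/L$, regardless of its number of rounds.
\end{proposition}
\begin{proof}
Put $D=\lceil10^4n^2\sigma\rceil$, so that $\log D=(1+o(1))L$. The problem is to output $\|x\|_2^2$ under the promise $\|x\|_\infty\le2D$. In each pass, store $\lceil n/p\rceil$ new coordinates modulo $4D+1$, and then add their squares to a counter. This takes $S=(1+o(1))nL/p$ bits.

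For $\|y\|_2\le D$, every element of $\calP_\sigma(y)$ is within $3D\sigma\sqrt n$ of $\|y\|_2^2$. Draw $y\sim\calN(0,s^2I_n)$ with $s^2=D^2/(16n)$, so that $\Pr[\|y\|_2>D]\le1/16$. After $n-1$ orthonormal measurements, $\|y\|_2^2$ is a known number plus $s^2W^2$, where $W$ is an independent standard normal variable. Success requires $W^2$ to lie in a given interval of length $6D\sigma\sqrt n/s^2\le1/100$. This has probability at most $1/10$. Since $1/16+1/10<3/4$, the dimension must be at least $n$.
\end{proof}

\section{Lifting Integer Sketches}
The next lemma replaces the pre-processing lemma of~\cite{GLWYZ25}.

\begin{lemma}[Pre-processing lemma]\label{lem:pre}
There is an absolute constant $C'$ such that the following holds. Let $A\in\Z^{r\times n}$ have entries bounded by $M\ge1$. Let $\theta\ge2$, $\eta\in(0,1/2]$, and $s\ge C'\theta\log(n/\eta)$. Then $\Z^n$ is $(s,\eta)$-smooth, and there is an $(s,\eta)$-smooth lattice $\calL\subseteq\Z^n\cap\ker A$ with
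\[n-\rank\calL\le r\left(1+\frac{\log(M\sqrt n)}{\log\theta}\right).\]
\end{lemma}
\begin{proof}
We may assume that $A$ has rank $r$. Let $\calL_0=\Z^n\cap\ker A$. Apply \eqref{eq:dual} to $\Z^n$ and the lattice of integer points in the row span of $A$. Together with Hadamard's inequality, this gives $\det\calL_0\le\sqrt{\det(AA^\top)}\le(M\sqrt n)^r$. Choose a sublattice $\calL\subseteq\calL_0$ that minimizes $\det(\calL)/\theta^{\rank\calL}$. The minimum exists because squared determinants are positive integers. Comparison with $\calL_0$ gives $\theta^{-\rank\calL}\le(M\sqrt n)^r\theta^{-(n-r)}$, which is the rank bound.

Let $\Gamma\subseteq\calL^*$ be primitive of rank $j$. Then $\calL\cap\Gamma^\perp$ has rank $\rank\calL-j$. Minimality and \eqref{eq:dual} give $\det\Gamma\ge\theta^{-j}$. Hence all sublattices of $\theta\calL^*$ have determinant at least $1$. In particular, its nonzero vectors have length at least $1$. By Theorem~\ref{thm:rm}, for large $C'$,
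\[\sum_{w\in\theta\calL^*\setminus\{0\}}e^{-2\pi^2(s/\theta)^2\|w\|_2^2}\le\tfrac12e^{\pi t_0^2-2\pi^2(s/\theta)^2}\le\eta.\]
So $\calL$ is $(s,\eta)$-smooth. The same calculation with $\theta\Z^n$ in place of $\theta\calL^*$ handles $\Z^n$.
\end{proof}

\begin{theorem}\label{thm:integer}
Let $A\in\Z^{r\times n}$ have entries bounded by $M\ge1$. Let $\theta\ge2$, $\delta\in(0,1/2]$, and $s=C'\theta\log(12n/\delta)$. There are a real matrix $A'$ with at most $r(1+\log(M\sqrt n)/\log\theta)$ rows and a randomized map $\Dec$ with the following property. Let $z\in\Z^n$, $\Sigma\succeq s^2I_n$, and $y\sim\calN(z,\Sigma-s^2I_n)$. Then $(y,\Dec(A'y))$ can be coupled with $x\sim\calD(z,\Sigma)$ so that, with probability at least $1-\delta$,
\[\Dec(A'y)=Ax\qquad\text{and}\qquad\|x-y\|_\infty\le s\sqrt{2\ln(48n/\delta)}.\]
If $\Sigma\succeq(\sqrt ns^2/\delta)I_n$, the same holds for $y\sim\calN(z,\Sigma)$.
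\end{theorem}
\begin{proof}
Put $\eta=\delta/12$, and take $\calL$ from Lemma~\ref{lem:pre}. Let the rows of $A'$ be an orthonormal basis of the orthogonal complement of its span. Then $A'y$ determines the projection $\Pi y$. The map $\Dec$ draws $x'\sim\calD(\Pi y,s^2I_n)$ and returns $Ax'$.

Given $y$, draw $x\sim\calD(y,s^2I_n)$. This is Gaussian randomized rounding, as in~\cite{Pei10}. Apply \eqref{eq:poisson} to $\calL$ and to $\Z^n$. For both $x$ and $x'$, the probability of a coset $c+\calL$, where $c\in\Z^n$, is within a factor $\frac{1+\eta}{1-\eta}$ of $\varphi^\perp_{s^2}(\Pi c-\Pi y)/\det\calL$. Since $A$ vanishes on $\calL$, we can couple $Ax$ and $Ax'$ to agree with probability at least $(\frac{1-\eta}{1+\eta})^2\ge1-4\eta$.

Completing the square and applying \eqref{eq:poisson} to $\Z^n$ gives $\E e^{\lambda(x_i-y_i)}\le2e^{\lambda^2s^2/2}$ for every real $\lambda$. So $\|x-y\|_\infty\le s\sqrt{2\ln(4n/\eta)}$, except with probability $\eta$.

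Now average over $y\sim\calN(z,\Sigma-s^2I_n)$. For each $c\in\Z^n$,
\[\Pr[x=c]\ge\frac{\E\varphi_{s^2}(c-y)}{1+\eta}=\frac{\varphi_\Sigma(c-z)}{1+\eta}.\]
Poisson summation gives $\sum_{c\in\Z^n}\varphi_\Sigma(c-z)=\sum_{w\in\Z^n}e^{-2\pi^2w^\top\Sigma w}\ge1$. So the law of $x$ is within $\eta$ of $\calD(z,\Sigma)$. This proves the first claim with error $6\eta=\delta/2$.

For the second claim, the eigenvalues $a_i$ of $s^2\Sigma^{-1}$ are at most $\delta/\sqrt n\le1/2$. Hence
\[\KL\big(\calN(z,\Sigma-s^2I_n)\,\|\,\calN(z,\Sigma)\big)=\tfrac12\sum_i\big(-a_i-\ln(1-a_i)\big)\le\tfrac12\sum_ia_i^2\le\delta^2/2.\]
By Pinsker's inequality, changing the law of $y$ costs at most $\delta/2$.
\end{proof}

Neither $A'$ nor $\Dec$ depends on $z$, so $z$ may have an arbitrary distribution on $\Z^n$. Suppose an estimator computes $f(x)$ from $Ax$, and $f$ is smooth in the sense that $f(x)=f(y)$ with high probability for the coupled pair. Then the same estimator computes $f(y)$ from $\Dec(A'y)$. This is the conclusion of~\cite[Theorem~1.1]{GLWYZ25}, with the improved parameters.

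\section{Applications to Streaming Lower Bounds}
In this section the dimension $n$ is sufficiently large, and algorithms have error $1/3$ on streams of length at most $n^{C_1}$ for a large absolute constant $C_1$. We assume $p\le n$, since otherwise the bounds are trivial.

\begin{corollary}\label{cor:use}
A $p$-pass $S$-bit algorithm for $\calP$ yields a $p$-round sketch of dimension at most $p^2S/\log n$, and a $(2p-1)$-round sketch of dimension at most $2pS/\log n$, with the following guarantee for a known $\rho>0$. For every $y$ with $\|y\|_2\le n$, with probability at least $0.65$, the output lies in $\calP(x)$ for some $x\in\Z^n$ with $\|x/\rho-y\|_2\le1$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to $\rho y$, with $L=\lceil\log n\rceil$, $\delta=1/100$, $\rho=\sigma\sqrt n$, and $D=n\rho$.
\end{proof}

Our hard inputs have the form $y=z+G$ with $G\sim\gamma$, and satisfy $\|y\|_2\le n$ with probability $1-o(1)$. We normalize the sketch as described before Proposition~\ref{prop:tight}. Let $I_j$ be the mutual information between $z$ and the answers of the first $j$ rounds. It equals the expected divergence of the posterior law of $z$ from its prior.

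\subsection{Heavy Hitters}
The input is promised to have a coordinate $i^*$ with $|x_{i^*}|>10^4\|x_{-i^*}\|_2$, and the goal is to find it. The real lower bound is due to Price and Woodruff~\cite{PW13}. We include a version of their argument.

\begin{lemma}\label{lem:hh}
For constant $p$, a $p$-pass algorithm for this problem uses $\Omega(\log^{1+1/p}n)$ bits.
\end{lemma}
\begin{proof}
Let $z=10^5\sqrt n\,e_{i^*}$ with $i^*$ uniform. With probability $1-o(1)$ we have $\|G\|_2+1\le3\sqrt n$, and then every vector within distance $1$ of $y$ satisfies the promise at $i^*$. So a $p$-round sketch of dimension at most $k=\lceil p^2S/\log n\rceil$ finds $i^*$ with probability at least $0.6$. Fano's inequality gives $I_p=\Omega(\log n)$.

Condition on the answers before round $j$. Let $K$ be the divergence of the posterior from the prior, and put $\Lambda=\lceil\ln(1+\|Q_jz\|_2^2/k)\rceil$. Under the prior, $\E\|Q_jz\|_2^2\le10^{10}k$. Under the posterior, Fact~\ref{fact:info}(3) therefore gives $\E\Lambda\le K+25$. The entropy of the nonnegative integer $\Lambda$ is at most $1+\E\Lambda$, by comparison with the distribution $(2^{-i-1})_{i\ge0}$. Given $\Lambda$, the new answer carries at most $k\Lambda/2$ nats about $z$, by Fact~\ref{fact:info}(4). Averaging over the earlier answers,
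\[I_j-I_{j-1}\le(k/2+1)(I_{j-1}+26).\]
Thus $I_p\le26(k/2+2)^p$, and $k=\Omega(\log^{1/p}n)$.
\end{proof}

The matching algorithm uses the idea of Indyk, Price, and Woodruff~\cite{IPW11} of raising the signal-to-noise ratio from one round to the next.

\begin{lemma}\label{lem:hhub}
For constant $p$, there is a $p$-pass algorithm for this problem with $O(\log^{1+1/p}n)$ bits.
\end{lemma}
\begin{proof}
Put $k=8\lceil\log^{1/p}n\rceil$, $b_1=64$, and $b_{j+1}=b_j^{k/8}$. Pass $j$ starts with a set $A_j\ni i^*$ such that $\|x_{A_j\setminus\{i^*\}}\|_2\le|x_{i^*}|/(100b_j)$. Initially $A_1=[n]$. For each $l\in[k]$, take new random functions $h_l:[n]\to[b_j]$ and $s_l:[n]\to\{\pm1\}$, and compute
\[\alpha_l=\sum_{i\in A_j}s_l(i)x_i,\qquad\beta_l=\sum_{i\in A_j}s_l(i)h_l(i)x_i.\]
By Chebyshev's inequality, with probability at least $0.99$ both $|\alpha_l-s_l(i^*)x_{i^*}|$ and $|\beta_l-h_l(i^*)\alpha_l|$ are at most $|x_{i^*}|/5$. In that case the element $c_l\in[b_j]$ nearest to $\beta_l/\alpha_l$ is $h_l(i^*)$. (If $\alpha_l=0$, put $c_l=1$.) So at least $3k/4$ of the $c_l$ are correct, with probability $1-e^{-\Omega(k)}$.

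Let $A_{j+1}$ consist of the $i\in A_j$ with $h_l(i)=c_l$ for at least $3k/4$ indices $l$. On the event above, $i^*$ survives, and every other survivor has $h_l(i)=h_l(i^*)$ for at least $k/2$ indices. For fixed $i\ne i^*$, the latter event has probability at most $2^kb_j^{-k/2}\le b_j^{-k/3}$. By Markov's inequality, the squared norm outside $i^*$ shrinks by a factor of at least $b_j^{k/4}$ with probability $1-o(1)$. This maintains the invariant. Also $nb_p^{-k/3}=o(1)$, so $A_{p+1}=\{i^*\}$ with probability $1-o(1)$.

The stored values $c_l$ and the random string determine the sets $A_j$. Since $\log b_p=O(\log n)$, the algorithm stores $O(k)$ numbers of $O(\log n)$ bits.
\end{proof}

\subsection{Spectral Low-Rank Approximation}
Here $n=d^2$ and the input is a $d\times d$ matrix. We use a spiked Gaussian matrix, as do Kacham and Woodruff~\cite{KW23}. For constant error, they prove that $k$ real measurements per round require $\Omega(\log(d^2/k)/\log\log d)$ rounds. The argument below also removes the factor $\log\log d$.

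\begin{lemma}\label{lem:lra}
A $p$-pass algorithm that finds $M'$ of rank at most one with $\|M-M'\|_{op}\le2\sigma_2(M)$ uses at least $2^{-O(p)}d^2\log d$ bits.
\end{lemma}
\begin{proof}
Let $z=100uv^\top/\sqrt d$ for independent uniform $u,v\in\{\pm1\}^d$. Take the $p$-round sketch of Corollary~\ref{cor:use}, and let $k$ be its dimension. With probability $1-o(1)$, every $M$ within Frobenius distance $1$ of $y$ has $\|M-z\|_{op}\le3\sqrt d$, and so $\sigma_2(M)\le3\sqrt d$. After division by $\rho$, the output is thus within operator distance $9\sqrt d$ of $z$ with probability at least $0.6$.

If one output is this close to two signals $z$ and $z'$, then
\[100\sqrt d\,\big(1-\ip{u}{u'}\ip{v}{v'}/d^2\big)=u^\top(z-z')v/d\le18\sqrt d,\]
so $|\ip{u}{u'}|\ge0.82d$. By Hoeffding's inequality, a fixed output is correct with probability $e^{-\Omega(d)}$. Fano's inequality gives $I_p=\Omega(d)$.

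We next bound the growth of $I_j$. For a positive semidefinite $K$ with $\|K\|_{op}\le1/4$ and a standard Gaussian $W\in\R^d$,
\begin{equation}\label{eq:mgf}
\E_ue^{u^\top Ku}=\E_W\E_ue^{\sqrt2\ip{K^{1/2}W}{u}}\le\E_We^{W^\top KW}=\det(I-2K)^{-1/2}\le e^{2\tr K}.
\end{equation}
Fix a matrix $Q$ with at most $k$ orthonormal rows. For fixed $v$, the quadratic form $u\mapsto\|Q(u\otimes v)\|_2^2$ has norm at most $d$ and trace $\sum_i\|Q(e_i\otimes v)\|_2^2$. This trace is a quadratic form in $v$ with norm at most $d$ and trace at most $k$. Two applications of \eqref{eq:mgf} give
\[\E_{u,v}\exp\big(\|Q(u\otimes v)\|_2^2/(8d)\big)\le e^{k/(2d)}.\]
Apply Fact~\ref{fact:info}(3) to the posterior before round $j$, and average. This gives $\E\|Q_j(u\otimes v)\|_2^2\le8d(I_{j-1}+\frac k{2d})$. By Fact~\ref{fact:info}(4),
\[I_j-I_{j-1}\le\tfrac12\E\|Q_jz\|_2^2\le4\cdot10^4\Big(I_{j-1}+\frac k{2d}\Big).\]
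Hence $I_p\le2^{O(p)}k/d$, and $k\ge2^{-O(p)}d^2$. The claim follows from $k\le p^2S/\log n$.
\end{proof}

\subsection{\texorpdfstring{$L_q$ Estimation, $q>2$}{Lq Estimation, q>2}}
\begin{lemma}\label{lem:lq}
For constant $q>2$, a $p$-pass algorithm that outputs a number in $[\|x\|_q,2\|x\|_q]$ uses $\Omega(n^{1-2/q}(\log n)/p)$ bits.
\end{lemma}
\begin{proof}
Choose a constant $c_q$ such that $\|G\|_q+1\le c_qn^{1/q}$ with probability $1-o(1)$, and put $\lambda=4c_qn^{1/q}$. By Corollary~\ref{cor:use}, a sketch of dimension $k\le2pS/\log n$ distinguishes $z=0$ from $z=\lambda e_i$, for uniform $i$, with constant advantage. Let $P_0$ and $P_i$ be the laws of its answers in these cases. As in~\cite{ACD13}, the chain rule gives
\[\frac1n\sum_{i=1}^n\KL(P_0\|P_i)=\frac{\lambda^2}{2n}\,\E_{P_0}\sum_j\sum_{i=1}^n\|Q_je_i\|_2^2\le\frac{\lambda^2k}{2n}.\]
By convexity and Pinsker's inequality, the left side is $\Omega(1)$. So $k=\Omega(n^{1-2/q})$.
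\end{proof}

\end{document}
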